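# The open $r$-spin Witten conjecture in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct open $r$-spin intersection numbers for every $r\ge2$ and every genus. We prove that their generating series is the logarithm of the wave function of the $r$-th Gelfand–Dickey hierarchy, as conjectured by Buryak, Clader and Tessler. The numbers count solutions of Witten's equation on graded $r$-spin surfaces with boundary values on a Lefschetz thimble. We compute them through an identity in homology between a graph sum of open virtual chains and the closed Witten class.

## 1. Introduction

Fix $r\ge2$ and put $D=\epsilon\,\partial/\partial T_1$. Let $L=D^r+\sum_{i\le r-2}u_iD^i$ and $\Phi$ be the formal solutions of
$$\epsilon\frac{\partial L}{\partial T_N}=[(L^{N/r})_+,L],\qquad \epsilon\frac{\partial\Phi}{\partial T_N}=(L^{N/r})_+\Phi\qquad(N\ge1)\tag{1}$$
with $L=D^r+T_1$ and $\Phi=1$ at $T_{\ge2}=0$. Witten's conjecture [W], proved by Kontsevich [K] for $r=2$ and by Faber, Shadrin and Zvonkine [FSZ] in general, says that the closed $r$-spin numbers form the tau function of $L$.

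Buryak, Clader and Tessler [BCT2, BCT3] conjectured that there is a geometric construction of *open* $r$-spin numbers in every genus $g$, with generating series $\log\Phi$. Here $g$ is the genus of the doubled surface. The following cases were known.

* **$r=2$, all $g$.** The construction is due to Pandharipande, Solomon and Tessler [PST, Te], and the formula to Buryak and Tessler [Bu, BT].
* **$g=0$, all $r$.** This is due to Buryak, Clader and Tessler [BCT1, BCT2].
* **$g=1$, all $r$.** This was proved in 2026 by Tessler and Zhao [TZ2], using the moduli spaces and orientations of [TZ1].

For $r\ge3$ and $g\ge2$ the numbers had not been defined. The Witten "bundle" is not a bundle there, and no orientation was known. Moreover, the positivity boundary condition of [BCT2] already fails in genus one [TZ2].

For $N=a+1+rd$ with $0\le a\le r-1$, put
$$N!_r=\prod_{i=0}^d(a+1+ri),\qquad T_N=\frac{r^d}{N!_r}\,t^a_d .$$

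**Theorem A.** *For all $r\ge2$ and $g\ge0$, Definition 8 gives rational numbers $\langle\tau^{a_1}_{d_1}\cdots\tau^{a_n}_{d_n}\sigma^k\rangle_g$ that are independent of all choices. The series*
$$F^o=\sum\frac{\epsilon^{g-1}}{n!\,k!}\langle\tau^{a_1}_{d_1}\cdots\tau^{a_n}_{d_n}\sigma^k\rangle_g\;t^{a_1}_{d_1}\cdots t^{a_n}_{d_n}s^k$$
*satisfies*
$$\exp F^o=\Phi(T_1,\dots,T_{r-1},\,T_r+s,\,T_{r+1},\dots).$$

After multiplying each number by the orientation sign $(-1)^m$, with $m$ as in (2) below, this is exactly the conjectured formula (§7.3). In particular the signed numbers equal those of [BCT2] for $g=0$, $k\ge1$, and those of [TZ2] for $g=1$. We compare with those constructions through this equality of numbers only.

The proof rests on Theorem B (§6), an open–closed formula for each topological type separately.

**The construction.** Earlier work requires a section of the spin bundle to lie on a real line along the boundary. We require it to lie on a curve asymptotic to the grading ray and to its rotation by $2\pi/r$. For $r=2$ this curve is an affine line. The condition gives an energy bound and a canonical orientation in every genus. It also forces solutions to degenerate, in codimension one, only at the boundary nodes where the forgetful condition of [PST] applies. No positivity condition is needed.

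**Credit and tools.** Lefschetz thimbles as boundary conditions go back to [HIV]; see also [FJY]. The graph sum of §6 is suggested by Gaiotto and Rastelli's view of the Kontsevich model as open string field theory [GR]. The Fourier description of $\Phi$ is in the spirit of [Bu, BY, DW]. We use without proof:

* the moduli spaces of [TZ1];
* the theorem of [FSZ], and the agreement of the analytic and algebraic Witten classes [M, CLL];
* the standard Fredholm theory of Cauchy–Riemann operators, including gluing of determinant lines [FOOO, Ch. 8], [Se, §11];
* extension and transversality for multivalued perturbations [FO], [Se, §9].

## 2. The equation

### 2.1 Graded surfaces

Let $\Sigma$ be a Riemann surface of genus $p$ with $h$ boundary circles, and put $g=2p+h-1$. It carries boundary marked points, and interior marked points $z_1,\dots,z_n$ with twists $a_i\in\{-1,0,\dots,r-1\}$. Points of twist $-1$ are called *holes*. An $r$-spin structure is a line bundle $S$ with $S^r\cong\omega_\Sigma(-\sum a_iz_i)$.

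A *grading* is a continuous choice of ray $v\subset S$ along the boundary minus the marked points, such that $v^r$ is positive on the oriented boundary. Near a boundary marked point $x=0$, trivialize $S$ by $(dx)^{1/r}$. Then $v|_{x>0}=e^{2\pi ij/r}v|_{x<0}$ for some $j\in\mathbb Z/r$, which we call the *type* of the point.

Doubling turns these objects into the graded $r$-spin surfaces of [BCT1, TZ1]. Type $1$ means legal of twist $r-2$, and type $0$ means illegal of twist $0$. We call points of type $0$ *free*. Boundary marked points have type $1$ unless declared free, and $k$ is their number. The types on a surface add up to $\sum a_i+1-g$ modulo $r$, so
$$m=\frac{k+g-1-\sum a_i}{r}\tag{2}$$
is an integer.

Stable graded surfaces form a compact orbifold with corners [TZ1, Theorem 2.8]. At a boundary node the two types add up to $1$. An interior node is either Neveu–Schwarz (NS), with twists adding up to $r-2$, or Ramond, with both twists $-1$ and the two fibres of $S$ identified. We regard a contracted boundary as a disc without special boundary points, attached at a Ramond node.

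### 2.2 Pieces and data

A *cap* is a disc component with exactly one interior special point. A *ghost* is a disc component with none.

Cut a surface at all its boundary nodes and at all interior nodes lying on caps, and erase all free points. The resulting connected surfaces are its *pieces*. There are three kinds of unstable pieces:

* *trivial discs*: ghosts with at most two boundary points;
* *bare caps*: caps with no boundary points;
* *bare annuli*: annuli with no special points.

We equip every surface with the following data.

**(D1)** A 2-form $\beta\ge0$ vanishing near the boundary of each component. It is zero on closed components and trivial discs, and nonzero on every other component. Let $\rho$ be the boundary density obtained by averaging harmonic measure against $\beta$. It is the inward normal derivative of the Green potential of $\beta$. On components with $\beta\ne0$ it is positive and real analytic.

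**(D2)** A semipositive Hermitian form $\chi$ on $S^\vee$ that is not identically zero on any closed component.

**(D3)** A perturbation $\nu$, which is a compactly supported fibre-preserving map $S\to\bar\omega\otimes S$.

**(D4)** A *frame* at each marked point $z_i$ of twist $\ge0$, that is, a nonzero vector of $T^*_{z_i}\Sigma\otimes\mathbb C^\infty$. No frame is chosen if $z_i$ lies on a bare cap; such surfaces carry no solutions, by Lemma 3.

The perturbation and the frames are multivalued. All data are invariant under isomorphisms, including those that permute marked points. They are smooth along strata. They are continuous across strata, meaning that they converge in $C^\infty$ away from the nodes and that the mass of $\beta$ converges. Locally uniformly in moduli, $\chi$ and $\nu$ vanish near the boundary and the special points, $\nu$ has bounded support, and $\beta$ vanishes near each non-nodal boundary point.

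We require *consistency*: **the data on a surface are the data of its pieces**, with branches chosen independently. On unstable pieces $\chi=\nu=0$. On bare caps $\beta$ is one fixed rotation-invariant form of mass $1$. Such data exist by Lemma 4.

### 2.3 Solutions

Consider the convex region bounded by a parabola, and the entire function,
$$\Pi=\{\eta^2:|\operatorname{Im}\eta|\le1\}=\{w:|w|-\operatorname{Re}w\le2\},\qquad \gamma(w)=\cosh\big(\tfrac\pi2\sqrt w\big).$$
The function $\gamma$ maps $\Pi$ homeomorphically onto the closed right half-plane, and it is a covering over $\mathbb C\setminus\{\pm1\}$.

Normalize the grading by $v^r=\rho$. A *solution* is a section $\xi$ of $S$, over all components except the trivial discs, that satisfies the following three conditions. We write $\alpha=\xi^r$, a $(1,0)$-form.

**(E1)** $\bar\partial\xi=i\chi\,\overline{\xi^{r-1}}+\nu(\xi)$.

**(E2)** On each boundary arc, $\xi=(u+i)^{2/r}v$ for a real function $u$, where $0<\arg(u+i)<\pi$.

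Thus $\alpha/\rho\in\partial\Pi$ on the boundary. The function $G=\gamma(\alpha/\rho)$ is holomorphic near the boundary and imaginary on it, so it extends by reflection.

**(E3)** Each special boundary point of a nontrivial component either is free, with $G$ regular there, or has type $1$, with $G$ having a simple pole there.

At a hole $z$ we define the *period* $P_z=-2\pi i\operatorname{Res}_z\alpha$.

## 3. Compactness

**Lemma 1.** *Along a convergent sequence of surfaces, $\rho$ converges on a complex neighbourhood of each non-nodal boundary point, and no mass of $\rho$ concentrates at the nodes.*

*Proof.* The Green potentials are nonnegative and have bounded boundary flux. By Harnack's inequality and reflection they subconverge away from the nodes on each bordered component. The limit is a nonnegative solution of the limiting Poisson equation, so it dominates the Green potential of the limiting $\beta$. Its boundary flux therefore dominates the limiting $\rho$. The total flux is at most $\lim\int\beta$, which is the mass of the limiting $\rho$. So equality holds. ∎

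**Proposition 2.** *Fix a topological type and a constant $C$. The solutions with $\operatorname{Re}P_z\ge-C$ at every hole form a compact space.*

*Proof.* Take a sequence of solutions on converging surfaces. Constants below are uniform along the sequence.

*Step 1: energy.* By (E2), $|\alpha|-\operatorname{Re}\alpha=2\rho$ on the boundary. By (E1), $d\alpha=-2r\chi|\xi|^{2r-2}$ plus a bounded term coming from $\nu$. Stokes' theorem gives
$$\int_{\partial\Sigma}|\alpha|+2r\int_\Sigma\chi|\xi|^{2r-2}=2\int_{\partial\Sigma}\rho-\sum_z\operatorname{Re}P_z+O(1).\tag{3}$$
So the left side is bounded. If we extend $\alpha$ by zero across the boundary, $\bar\partial\alpha$ is a measure of bounded mass.

*Step 2: the interior.* Let $A$ be the $L^1$ norm of $\alpha$ outside fixed small neighbourhoods of the nodes and holes. Cauchy's formula in these neighbourhoods bounds the norm outside any smaller ones by a constant times $A+1$.

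Suppose $A\to\infty$. By the bound on $\bar\partial\alpha$, the forms $\alpha/A$ subconverge in $L^1_{\rm loc}$ to a nonzero form whose extension by zero is holomorphic. Such a form vanishes on every bordered component. By (3) it vanishes where $\chi>0$, hence on every closed component. This is a contradiction.

So $A$ is bounded. By (3), $\bar\partial\xi$ is bounded in $L^2$. Elliptic bootstrapping gives a subsequence converging smoothly in the interior away from the nodes. Near interior nodes $\xi$ is holomorphic, and the maximum principle gives convergence there too.

*Step 3: non-nodal boundary points of nontrivial components.* Choose a coordinate $z$ with $\rho=dz$, centred at the marked point if there is one. These coordinates converge by Lemma 1. Write $\alpha=f\,dz$. Cauchy's formula gives
$$|f|\le C/\operatorname{Im}z,\qquad\text{so}\qquad \log|G|\le C|\operatorname{Im}z|^{-1/2}\tag{4}$$
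on both sides of the axis. The last bound is integrable. The sub-mean-value inequality therefore bounds the holomorphic functions $zG$ locally uniformly, and they subconverge. Since $\gamma$ is a covering near $i\mathbb R$, the sections converge up to the boundary away from the marked point. The limit satisfies (E2).

*Step 4: boundary half-nodes.* Cauchy's formula in the neck gives (4) for the limit $f$ on a punctured half-disc. We claim that $G$ is meromorphic at $0$.

Suppose a subharmonic function on a punctured disc is at most $C|\operatorname{Im}z|^{-1/2}$, or at most $C\log(1/|\operatorname{Im}z|)$. Averaging over discs of radius $|z|/2$ gives a bound of the same form with $|z|$ in place of $|\operatorname{Im}z|$.

Apply this to $(|\operatorname{Im}\sqrt f|-1)_+$, extended by zero to the lower half-disc. This function is $O(|z|^{-1/2})$ and vanishes on the real axis, so it is bounded by the Phragmén–Lindelöf principle. Hence $f/M\in\Pi$ for some $M$. Then $\gamma(f/M)$ has nonnegative real part, so it is $O(1/\operatorname{Im}z)$. This gives $|\operatorname{Re}\sqrt f|\le C\log(1/\operatorname{Im}z)$. Applying the same remark to $\log|G|$ yields $|G|\le|z|^{-C}$, which proves the claim.

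*Step 5: types.* We now know that $G$ is meromorphic at each special boundary point of a nontrivial component. If $G$ is regular there, then $f$ is regular and nonzero, and the type is $0$.

If $G$ has a pole of order $l$, then $\sqrt f=-\frac{2l}\pi\log z+(\text{holomorphic})$. Since $\operatorname{Im}\sqrt f=\pm1$ on both sides, we get $l=1$, with $\operatorname{Im}\sqrt f=1$ on the right and $-1$ on the left. Comparison with (E2) shows that the type is $1$. So the limit satisfies (E3). ∎

Step 5 is what replaces the positivity condition: no other type can occur on a nontrivial component.

## 4. The virtual chains

### 4.1 Index and transversality

Near the boundary, use $G\in\mathbb{CP}^1$ as the unknown. Then (E2) is the totally real condition $G\in i\mathbb R\cup\{\infty\}$, and the marked points are the poles of $G$.

Allow these points to move. Up to a finite-rank term, the linearized problem is a Cauchy–Riemann operator $D_E$ on a line bundle $E$. This bundle is $S$ in the interior and $G^*T\mathbb{CP}^1$ near the boundary. Its real boundary line is oriented by increasing $u$.

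Along the boundary, $\alpha/\rho$ winds once around $0$ for each marked point. So $\alpha$ has $k+g-1$ zeros and $\xi$ has $m$ zeros, counted algebraically. As a section of $E$, $\xi$ points out of $\Pi$ along the boundary. Hence $E$ has Maslov index $2m$, and the expected dimension is
$$(2m+1-g)+(3g-3+2n)=2(m+g-1+n).\tag{5}$$
This is the dimension $3g-3+k+2n$ of the moduli space minus the expected rank of the Witten bundle,
$$\big((r-2)(g-1+k)+2\textstyle\sum a_i\big)/r.\tag{6}$$
Each free marked point adds $1$ to (5).

**Lemma 3.** *On a bare cap of twist $-1$ the solutions are $\alpha=c\rho$ with $c=-P\in\partial\Pi$. A bare cap of twist $\ge0$ has no solutions. A bare annulus has two. All these solutions are regular.*

*Proof.* Extend $\rho$ from one boundary circle as a rotation-invariant holomorphic form. The holomorphic function $\alpha/\rho$ sends each boundary circle into a parabola, which is contractible. So it has zero area and is constant. If the twist is $\ge0$ it vanishes at the centre, but $0\notin\partial\Pi$.

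On the cap, $E$ has Maslov index $0$, so $D_E$ is onto. On the annulus the constant lies in $\partial\Pi\cap(-\partial\Pi)=\{\pm2i\}$. The two parabolas meet transversally, and Fourier expansion shows that $D_E$ is invertible. ∎

**Lemma 4.** *There are consistent data such that, over each stratum, the solutions are cut out transversally. Over a stratum of codimension $c$ they have dimension (5) minus $c$.*

*Proof.* On bare annuli choose an automorphism-invariant $\beta$. Let it converge to the form on two bare caps as the annulus becomes long, and let it tend to zero as the annulus becomes thin.

Treat ghosts first, then caps, then all other stable topological types, in each class by increasing dimension. Consistency prescribes the data on the closed set of surfaces having a boundary node or a node on a cap. The prescriptions agree on overlaps because cutting and erasing commute. Indeed, erasing a free point contracts only a trivial disc, and it preserves the types of the other points.

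The conditions on $\beta$ and $\chi$ are convex, so these extend by partitions of unity. The multisection $\nu$ extends. The frames extend by general position in $\mathbb C^\infty$.

Now perturb $\nu$ off the prescribed set. An element of the cokernel that vanishes on an open subset of every component is zero. So Sard–Smale gives transversality on all remaining strata.

For the same reason we can make the evaluation at the holes transverse to countably many given maps. We take these to be the products of the zero section, of the loci $P\in\pm\partial\Pi$, and of the evaluation maps of the caps already treated. This makes the matching conditions at Ramond nodes on caps transverse, except between two caps of the same topological type. In that case distinct solutions can be perturbed independently, because $\nu$ depends on $\xi$. Isomorphic solutions match only when $P=0$, where the evaluation is already a submersion. Bare pieces are covered by Lemma 3.

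For the dimension we check that (6) is additive. At interior nodes this is the usual gluing of indices. Cutting a boundary node of types $(0,1)$ preserves the total of $g-1+k$, and a trivial disc with one point of type $1$ contributes zero. By (E3), nodes of other types can only join trivial discs into closed cycles. Such a cycle has as many nodes as discs, so it also contributes zero. ∎

Fix such data. A surface with a single boundary node and no free marked points has no trivial disc, because the types on a ghost add up to $1$. So the codimension-one strata of solutions have either one boundary node of types $(0,1)$ or one contracted boundary.

### 4.2 Chains and gluing

Call a compact subset of a stratified space *$d$-small* if it is covered by countably many smooth images of manifolds of dimension $\le d$. Its Čech homology vanishes above degree $d$. A *$d$-chain* is an element of $\varinjlim\check H_d(A,B;\mathbb Q)$, where $A$ is $d$-small and $B\subset A$ is $(d-1)$-small.

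Chains form a complex, and a cycle has a homology class. Chains can be multiplied, pushed forward by continuous maps that are smooth on strata, and pulled back to circle bundles. A $d$-chain whose image is $(d-1)$-small pushes forward to zero; we then call it *degenerate*.

An oriented compact solution space $\mathcal X$ defines a chain $[\mathcal X]$. Points carry their branch weights and the factor $1/|\mathrm{Aut}|$. The boundary of this chain is determined at generic points of the codimension-one strata.

**Lemma 5.** *Consider a solution on a surface with only interior nodes, or with a single boundary node. Near it, each branch of $\mathcal X$ is the zero set of a continuous map $\kappa:Q\times U\to\mathbb R^e$ that is smooth on strata. Here $Q$ is the space of gluing parameters and $U$ is a finite-dimensional manifold.*

*Proof.* We show that the equation is affine linear in each neck, and that its solutions there depend continuously on the gluing parameter. In an interior neck $\xi$ is holomorphic, and this follows from its Laurent expansion.

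A boundary neck is $xy=-\delta$, with $x=0$ the free half-node. The square root $\eta=\sqrt{\alpha/dx}$ has positive imaginary part on both real segments. For a nearby solution, the winding of $\eta$ around the boundary of the neck is zero, by the local forms in Step 5 of Proposition 2. So $\eta$ is single-valued and has no zeros, and $\xi$ and $\eta$ determine each other.

Condition (E2) becomes $\operatorname{Im}\eta=\sqrt{\rho/dx}$. Its solutions are
$$\eta\sqrt{dx}=\eta_\delta+\sum_{j\ge0}a_jx^j\sqrt{dx}+\sum_{j\ge0}b_jy^j\sqrt{dy},\qquad a_j,b_j\in\mathbb R,$$
where $\eta_\delta$ is the Cauchy transform of the half-form $\sqrt\rho$. By Lemma 1, $\sqrt\rho$ converges in $L^2$, so $\eta_\delta$ converges at both ends of the neck as $\delta\to0$. At the $x$-end the last sum is $O(\sqrt\delta)$ in operator norm, and symmetrically at the $y$-end.

Matching the neck solutions with solutions on the rest of the surface gives a family of Fredholm maps. They are smooth in the function variables, and they and their derivatives are continuous in the moduli. Lyapunov–Schmidt reduction gives $\kappa$. ∎

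Locally, $[\mathcal X]$ is the cap product of $[Q\times U]$ with the pullback under $\kappa$ of the generator of $H^e(\mathbb R^e,\mathbb R^e\setminus0)$. This construction commutes with taking boundaries. Hence each transverse face occurs in $\partial[\mathcal X]$ with multiplicity one and with the boundary orientation. The same holds after a real blow-up of an interior gluing parameter.

### 4.3 Orientation

Let $T=T\Sigma(-\sum z_i)$, with its real boundary line. The tangent space of $\mathcal X$ is $\operatorname{ind}D_E-\operatorname{ind}\bar\partial_T$.

Both $E$ and $T$ have oriented boundary lines, which trivialize them on a collar. Pinch a circle parallel to each boundary circle. Each index then becomes a complex virtual space plus one copy of $\mathbb R$ for each boundary circle. So, up to complex summands, the tangent space is a sum of virtual spaces $\mathbb R-\mathbb R$, one for each circle. These have even dimension, so no ordering of the circles is needed.

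We orient $\mathbb R-\mathbb R$ once and for all, so that the cap with $a=0$ and $k=1$ counts positively (Lemma 7). This orients $\mathcal X$ in every genus, compatibly with gluing at interior nodes. If there is a free point, we put its positive tangent direction first.

**Lemma 6.**

(a) *There are universal signs $\varepsilon_1,\varepsilon_2$ such that the face given by a boundary node equals $\varepsilon_i$ times the solution space of the cut surface. Here $i=1$ if the two half-nodes lie on different circles of the cut surface, and $i=2$ otherwise.*

(b) *Suppose a boundary circle carries a distinguished point. Let $\mathcal Y$ be the stratum where this circle lies on a cap attached at a node. It is the product of the solution spaces of the two sides in the NS case, and their fibre product over the period in the Ramond case. Real blow-up along $\mathcal Y$ creates a face. This face is the circle bundle over $\mathcal Y$ recording the direction of the distinguished point, with the fibre first and oriented as the boundary circle. Its multiplicity is $r$ in the NS case and $1$ in the Ramond case.*

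*Proof.* (a) The sign compares two orientations under linear gluing at the node. Linear gluing at this node commutes with pinching interior circles of the cut surface. So we may pinch off the one or two circles that contain the half-nodes and discard the rest, which has even index.

What remains is two discs with one point each, or one disc with two ordered points, carrying trivialized bundles. The other marked points do not enter, since $E$ and its oriented boundary line are continuous across them. Each of the two families of linear problems is connected, so each gives a single sign.

(b) Write the neck as $zw=q$, where $w$ is the coordinate on the cap and the distinguished point is $w=1$. The new face is the circle of $\arg q$ with the reversed orientation. The distinguished point is at $z=q$, and the boundary circle is oriented by decreasing $\arg z$. This gives the stated orientation.

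There are $r$ ways to glue the spin bundles across the neck. In the NS case all of them are allowed. In the Ramond case the period is generically nonzero, and exactly one gluing matches the two sections. ∎

We show in §6.4 that $\varepsilon_1=\varepsilon_2=1$.

## 5. Discs, and the definition of the numbers

From now on boundary marked points are unlabelled unless stated otherwise.

**Lemma 7.**

(a) *For $0\le a\le r-1$, the cap of twist $a$ with $k=a+1$ has solution count $1/k$.*

(b) *The map $-P$ identifies the solutions on the cap of twist $-1$ whose only boundary point is free with the oriented boundary $\partial\Pi$.*

(c) *For the cap of twist $-1$ with $k=r$, we have $(-P)_*[\mathcal X]=[\Pi]$.*

(d) *The ghost with $k=r+1$ has solution count $\varepsilon_1/(r+1)$.*

*Proof.* (a) Deform the data linearly to $\chi=\nu=0$ and the form $\beta$ of the bare cap. The proof of Proposition 2 applies throughout to the component carrying the interior point.

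If a tree of ghosts with $k'\ge2$ marked points split off, its half-node on that component would have type $k'$. This forces $k'=k=r$. The component is then a bare cap, which has no solutions. So nothing degenerates and the count is constant.

At the end of the deformation $\rho=dw/2\pi iw$. The function $G$ is holomorphic in the disc and extends by reflection to a rational function of degree $k$. Since $G-1$ vanishes to order $k$ at $0$,
$$G=\frac{1+cw^k}{1-cw^k},\qquad|c|=1 .$$
Conversely, each such $G$ gives exactly one solution, with $\alpha/\rho=(\gamma|_\Pi)^{-1}(G)$. Up to rotation there is one solution, with automorphism group $\mathbb Z/k$. It is regular because $m=0$. The function $u$ decreases along every arc, so the isomorphism $\ker\bar\partial_T\to\ker D_E$ has the same sign for all $k$.

(b) For the solution in (a) with $k=1$, moving a free point forward decreases the value of $u$ at that point. The bare cap has the same linear data $E$ and $T$. So its solutions are also oriented by decreasing $u$. The curve $(u+i)^2$ then runs counterclockwise around $\Pi$.

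(c), (d) The map $-P$ is proper by Proposition 2. As in (a), the only face consists of a ghost with $r+1$ points attached at a free point of a bare cap. Let $c$ be $\varepsilon_1(r+1)$ times the count in (d). By (b), $\partial(-P)_*[\mathcal X]=c[\partial\Pi]$. By (3) the image misses a left half-plane. Hence $(-P)_*[\mathcal X]=c[\Pi]$.

The fibre over $0$ consists of the solutions with $\xi(z)=0$, which are the solutions of twist $r-1$. The proof of (a) counts them as $1/r$. Since $-P=2\pi i\,\xi(z)^r$, the degree near $0$ is $1$. So $c=1$. ∎

**Contracted boundaries.** Suppose a boundary circle has no marked points. By Lemma 3, the face where it contracts is the space of solutions in which the circle is replaced by a hole with $P\in\partial\Pi$.

To find its sign, add a free point to the circle. After the blow-up of Lemma 6(b) we get a circle bundle $\pi^*\mathcal X$, and $\partial\pi^*=-\pi^*\partial$. By Lemmas 6(b) and 7(b), the face is therefore $-\{P\in\partial\Pi\}$. It is cancelled by the boundary of $\{P\in\Pi\}$.

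For twists in $\{0,\dots,r-1\}$ we accordingly define
$$[\mathcal X]^{\rm vir}=\sum_J[\mathcal X^J].$$
Here $J$ runs over the sets of circles without marked points. The space $\mathcal X^J$ consists of the solutions on stable surfaces in which the circles in $J$ are replaced by holes with $P\in\Pi$. When we map to a moduli space of surfaces, a hole is regarded as a contracted boundary. Only the faces of Lemma 6(a) then remain in $\partial[\mathcal X]^{\rm vir}$.

The frames define a map $\mathsf f$ to $(\mathbb{CP}^\infty)^n$, and $\mathsf f$ pulls the $i$-th copy of $\mathcal O(1)$ back to the cotangent line at $z_i$. Write $\psi_i$ for its first Chern class. On each remaining face, $\mathsf f$ does not depend on the position of the free half-node. If that half-node lies on a bare annulus, $\mathsf f$ does not depend on the annulus at all. So these faces are degenerate, and $\mathsf f_*[\mathcal X]^{\rm vir}$ is a cycle.

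**Definition 8.** For $2g-2+k+2n>0$, put
$$\langle\tau^{a_1}_{d_1}\cdots\tau^{a_n}_{d_n}\sigma^k\rangle_g=k!\int_{\mathsf f_*[\mathcal X]^{\rm vir}}\psi_1^{d_1}\cdots\psi_n^{d_n},$$
summed over all connected bordered topological types of doubled genus $g$.

Equivalently, we count solutions at which generic multisections of the cotangent lines vanish. These multisections satisfy the forgetful boundary condition of [PST].

**Closed surfaces.** Let $c_W$ be Witten's class, of complex degree $\deg c_W$. Put
$$\Big\langle\prod\tau^{a_i}_{d_i}\Big\rangle^c_p=(-1)^{\deg c_W}\int_{\overline{\mathcal M}^{1/r}_{p,a}}c_W\prod\psi_i^{d_i}.$$
In this normalization $\langle\tau_0^a\tau_0^b\tau_0^c\rangle_0^c=1/r$ when $a+b+c=r-2$.

**Lemma 9.** *For $h=0$ we have $\int_{[\mathcal X]}\prod\psi_i^{d_i}=\langle\prod\tau^{a_i}_{d_i}\rangle^c_p$.*

*Proof.* For $\nu=0$, Stokes' theorem shows that $\xi=0$ is the only solution. By Lemma 5, $[\mathcal X]$ represents the localized Euler class of (E1).

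Choose a finite-rank bundle $B$ of $(0,1)$-forms spanning $H^1(S)$. Let $w(\xi)\in B$ be the metric dual of $b\mapsto\operatorname{Re}\int b\wedge\xi^{r-1}$. Interpolate linearly between $i\chi\overline{\xi^{r-1}}$ and $-w(\xi)$. By Stokes' theorem and Serre duality, no nonzero solution appears.

So the class is the localized Euler class of the section $\bar\partial\xi+w(\xi)$ of $B$ over $\bar\partial^{-1}B$. This is Witten's definition [W], and for twists $\le r-2$ it gives $(-1)^{\deg c_W}c_W$ [M], [CLL, §5].

If some twist is $r-1$, then $c_W=0$. On our side, regard the point as a hole with the constraint $P=0$, and deform the constraint to $P=1$. There are then no solutions, by (3) with $\nu=0$. ∎

## 6. The open–closed formula

Put $W(s)=s^r$. Write $W[s_1,\dots,s_l]$ for its divided difference, the complete symmetric polynomial of degree $r+1-l$.

### 6.1 Coloured chains

A *shape* $v$ is a connected topological surface with:

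* labelled interior points, with twists in $\{0,\dots,r-1\}$;
* labelled boundary points, called *legs*;
* a variable, its *colour*, on each component of the boundary minus the legs.

Circles without legs have distinct colours. We require $v$ to be stable, or to be the *exceptional disc*, which has one interior point and no legs.

Let $M_v$ be the compactified moduli space of surfaces of shape $v$, without spin structure but with frames. For the exceptional disc $M_v=\mathbb{CP}^\infty$.

Place any number of further marked points on the boundary, each weighted by the colour at its position. Take $[\mathcal X]^{\rm vir}$, with the legs of type $1$, and push it forward to $M_v$ by forgetting the further points. Call the sum $C_v$. By (5) it is even-dimensional, and in each dimension it is polynomial in the colours.

For a leg $\ell$, define $C_v^\ell$ in the same way but with $\ell$ free. Put $W[\ell]=W[s,s']$, where $s$ and $s'$ are the colours on the two sides of $\ell$.

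A *graph* $\Gamma$ of shape $v$ is a topological type of degeneration of $v$ with only boundary nodes; we allow the graph with no nodes. Its vertices are shapes, with the induced colours, and its edges are pairs of legs. Let $C_\Gamma$ be the image in $M_v$ of the product of the chains of its vertices. Define $C^\ell_\Gamma$ likewise. For an edge $e=\{\ell,\ell'\}$ put $W[e]=W[\ell]=W[\ell']$.

Smooth the nodes of $\Gamma$ one at a time, and let $\varepsilon(\Gamma)$ be the product of the signs of Lemma 6(a). This does not depend on the order, because the two kinds of smoothing change the number of circles by $-1$ and $+1$.

**Lemma 10.**
$$\partial C_v=\sum_{\ell}W[\ell]\,C_v^\ell+\sum_{\Gamma\text{ with one edge }\{\ell,\ell'\}}\frac{\varepsilon(\Gamma)}{|\mathrm{Aut}\,\Gamma|}\big(C_\Gamma^\ell+C_\Gamma^{\ell'}\big).$$

*Proof.* Apply Lemma 6(a). The faces whose node survives in $M_v$ give the second sum.

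In any other face, one side is a ghost carrying at most one leg, and it is contracted in $M_v$. The face is degenerate unless the solution space of this ghost has dimension zero. So the ghost has $r+1$ points of type $1$, and the free half-node lies on the other side. By Lemma 7(d), the ghost with its distinguished half-node contributes the factor $\varepsilon_1\cdot\varepsilon_1=1$.

If the ghost carries no leg, the free point is forgotten and the face is degenerate. If it carries the leg $\ell$, the free point takes the place of $\ell$. The other $r-1$ points lie on the two sides of $\ell$ and contribute $\sum_i s^is'^{\,r-1-i}=W[\ell]$. ∎

Define
$$Z_v=\sum_\Gamma\frac{\varepsilon(\Gamma)}{|\mathrm{Aut}\,\Gamma|}\prod_{e}\frac{-1}{W[e]}\;C_\Gamma,\tag{7}$$
and define $Z^\ell_v$ in the same way with $\ell$ free.

Apply Lemma 10 at every vertex. For a half-edge $\ell$ of an edge $e$, the chain $C_\Gamma^\ell$ appears twice. It comes from $\Gamma$ with the factor $W[\ell]\cdot(-1/W[e])=-1$, and from the graph with $e$ smoothed with the factor $+1$. These cancel, so
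$$\partial Z_v=\sum_{\ell\text{ a leg of }v}W[\ell]\,Z_v^\ell.\tag{8}$$
In particular, **if $v$ has no legs, then $Z_v$ is a cycle.**

### 6.2 Closing one boundary

Let $v$ have no legs, and fix a boundary circle of $v$, of colour $s$. Let $v^+$ be $v$ with one leg $\ell$ on this circle. Let $v(a)$ be $v$ with the circle replaced by an interior point of twist $a$. Let $\iota:M_{v(a)}\to M_v$ be the map onto the face where the circle is contracted.

The forgetful map $M_{v^+}\to M_v$ is a circle bundle away from this face. Blowing up the preimage of the face gives an oriented circle bundle $\pi:\mathbb S\to M_v$. Let $\mathsf e$ be its Euler class.

Over the face, $\mathbb S$ is the circle of directions at the new point, traversed clockwise. So $\iota^*\mathsf e$ is the $\psi$ class of that point. For the exceptional disc there is no such face, and $\mathsf e=-\psi_1$.

**Proposition 11.** *In the homology of $M_v$,*
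$$W'(s)\,[Z_v]+\mathsf e\cap\partial_s[Z_v]=-r\sum_{a=0}^{r-2}s^{r-2-a}\,\iota_*[Z_{v(a)}].\tag{9}$$
*For the exceptional disc the right side is zero.*

*Proof.* Let $\Theta$ be the lift of $Z_{v^+}$ to $\mathbb S$.

*Step 1: $\pi_*\Theta=\partial_sZ_v$.* Forget $\ell$ in each graph. If its vertex is still a shape, the resulting terms add up to the derivative of that vertex's chain.

Otherwise the vertex is a trivalent ghost subdividing an edge with colours $s,s'$. Its chain is $\varepsilon_1W[s,s,s']$ times a point, and the extra edge carries the sign $\varepsilon_1$. Together with its two edges it contributes $W[s,s,s']/W[s,s']^2$. This is the derivative of $-1/W[s,s']$ in the first argument. The Leibniz rule gives the claim.

*Step 2: the boundary of $\Theta$.* Write $Z_v=Z^\circ+Z^\bullet$, where $Z^\bullet$ collects the terms in which the circle is a hole. By (8), the faces that exist before the blow-up contribute $W'(s)Z^\ell_{v^+}$. The free leg runs once around the circle, so this is $W'(s)\,\pi^*Z^\circ$.

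The new faces are those of Lemma 6(b). In them the circle meets no edge of the graph and lies on a cap. The cap carries $\ell$, so it has $m\ge0$, and its solution space has dimension $2m$. The cap is contracted in $M_v$.

Suppose the node is NS, with twist $b=r-2-a$ on the cap. The face is degenerate unless $m=0$. By Lemma 7(a), the cap with its distinguished point then contributes $s^b$. By consistency of the data, the other sides add up to $Z_{v(a)}$. Including the multiplicity $r$, we get $rs^b\,\pi^*\iota_*Z_{v(a)}$.

Suppose the node is Ramond. The cap has $rm$ marked points, so $m\ge1$. The fibre product has dimension $2m-2$ more than the other side, so the face is degenerate unless $m=1$. By Lemma 7(c) the cap then imposes $P\in\Pi$, with weight $rs^{r-1}$. We get $W'(s)\,\pi^*Z^\bullet$.

Altogether $\partial\Theta=\pi^*Y$, where
$$Y=W'(s)Z_v+r\sum_{a=0}^{r-2}s^{r-2-a}\iota_*Z_{v(a)} .$$

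*Step 3.* Let $\mathbb D$ be the disc bundle bounded by $\mathbb S$. The chain $\mathbb D|_Y-\Theta$ is a cycle in $\mathbb D$. It is homologous to its projection $-\pi_*\Theta$ in the zero section. Capping with the Thom class gives $[Y]=-\mathsf e\cap[\pi_*\Theta]$, which is (9). ∎

For the exceptional disc, (9) says $\partial_s\int_{Z_v}\psi^{d+1}=rs^{r-1}\int_{Z_v}\psi^d$. By (5), each integral is a monomial in $s$. Starting from Lemma 7(a), we obtain
$$\int_{Z_v}\psi^d=\frac{r^d}{N!_r}\,s^N,\qquad N=a+1+rd.\tag{10}$$

### 6.3 Closing all boundaries

**Theorem B.** *Let $v$ be a shape of genus $p$ without legs, with twists $a_1,\dots,a_n$ and with $h$ circles coloured $s_1,\dots,s_h$. Assume $2p-2+n+h>0$. Then*
$$\int_{Z_v}\prod_{i=1}^n\psi_i^{d_i}=\sum_{\substack{0\le b_j\le r-2\\ e_j\ge0}}\Big\langle\prod_{i=1}^n\tau^{a_i}_{d_i}\prod_{j=1}^h\tau^{b_j}_{e_j}\Big\rangle^c_p\;\prod_{j=1}^h\Big(-\frac{N_j!_r}{r^{e_j}}\cdot\frac{s_j^{-N_j}}{N_j}\Big),$$
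*where $N_j=b_j+1+re_j$.*

*Proof.* Put $\lambda=s^r$ and divide (9) by $W'(s)$:
$$(1+\mathsf e\,\partial_\lambda)[Z_v]=-\sum_{b=0}^{r-2}\lambda^{-(b+1)/r}\,\iota_*[Z_{v(b)}].$$
The class $\mathsf e$ is pulled back from the finite-dimensional moduli space without frames, so it is nilpotent. Inverting the operator on the left gives
$$[Z_v]=-\sum_{b,e}\frac{N!_r}{r^e}\cdot\frac{s^{-N}}N\;\iota_*\big(\psi^e\cap[Z_{v(b)}]\big),\qquad N=b+1+re.$$
Apply this to each circle in turn, and then use Lemma 9. ∎

Each $\mathsf f_*C_\Gamma$ is a product of cycles. So the left side of Theorem B is the graph sum (7) with open intersection numbers at the vertices.

### 6.4 The signs

We apply Theorem B twice, with $p=0$ and all $a_i=d_i=0$. By (2) and (5), the only vertices that can contribute are ghosts and the cap of twist $0$ with one leg.

For $h=1$ and $n=2$, the only graph joins two caps by an edge. We get
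$$-\frac{\varepsilon_1}{W'(s)}=-\frac1r\,s^{1-r},$$
so $\varepsilon_1=1$.

For $h=2$ and $n=1$, the cap is joined to a trivalent ghost carrying a loop, and there are two colourings. At $s_1=s_2=s$ we get
$$\varepsilon_2\,\frac{W''(s)}{W'(s)^2}=\frac{r-1}r\,s^{-r},$$
so $\varepsilon_2=1$. Hence $\varepsilon(\Gamma)=1$ for all $\Gamma$.

**Remark.** For $n=0$ all vertices are ghosts. Theorem B then expresses the closed $r$-spin numbers as a sum over ribbon graphs, with vertex weights $W[s_{j_1},\dots,s_{j_l}]$ and edge weights $-1/W[s_i,s_j]$. For $r=2$ this is Kontsevich's identity [K]. For general $r$ it was deduced from [FSZ] in [BCEG]; the proof above does not use [FSZ].

As an independent check of the signs, take $p=h=1$. The two ribbon graphs give
$$\Big(-\frac{(r-1)^2}{24r}+\frac{(r-1)(r-2)}{24r}\Big)s^{-r-1}=-\frac1r\cdot\frac{r-1}{24}\,s^{-r-1},$$
which recovers the known value $\langle\tau_1^0\rangle^c_1=(r-1)/24$.

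## 7. Proof of Theorem A

### 7.1 A Fourier transform

Suppose all $a_i=d_i=0$. Then (2) and (5) force $k=(r+1)(1-g)-rn$. With Lemma 7 and §6.4 this gives
$$F^o|_{T_{\ge2}=0}=\frac1\epsilon\Big(\frac{s^{r+1}}{r+1}+T_1s\Big).\tag{11}$$
Put $V=F^o-s^{r+1}/((r+1)\epsilon)$. By (2) and (5), the coefficient in $V$ of each monomial in $T$ is a polynomial in $s$ and $\epsilon^{\pm1}$.

For a polynomial $f(y)$, let $\mathbb E_s[f]$ be its normalized formal expectation for the weight
$$\exp\Big(\frac1\epsilon\Big(\frac{y^{r+1}}{r+1}-s^ry\Big)\Big)dy,$$
expanded at the critical point $y=s$. The propagator is $-\epsilon/W'(s)$. Since $\mathbb E_s[y^k]=s^k+(\text{lower powers of }s)$, the map $f\mapsto\mathbb E_s[f]$ is injective.

By Wick's theorem, $\log\mathbb E_s[e^{V(T,y)}]$ is a sum over connected graphs with at least one vertex coming from $V$. An $l$-valent vertex carries $\partial_s^lF^o$, with the ghost term omitted when $l\le2$.

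Now set all colours in (7) equal to $s$, and sum over shapes with $n,h\ge1$, with weight $\epsilon^{g-1}/(n!\,h!)$. A graph is the same as a collection of surfaces together with a pairing of their legs, and $g-1=\sum_v(g_v-1)+\#\{\text{edges}\}$. So this sum equals the Wick sum.

Put
$$\tau=\exp\sum\frac{\epsilon^{2p-2}}{n!}\Big\langle\prod\tau^{a_i}_{d_i}\Big\rangle^c_p\prod t^{a_i}_{d_i},\qquad [s^{-1}]=\Big(\frac{s^{-N}}N\Big)_{N\ge1}.$$
By (10), the exceptional discs contribute $\sum T_Ns^N/\epsilon$. By Theorem B, each boundary circle of any other shape acts on $\log\tau$ as $-\epsilon\sum_N\frac{s^{-N}}N\partial_{T_N}$. Taylor's formula gives
$$\mathbb E_s\big[e^{V(T,y)}\big]=\frac{\Psi(T,s)}{\Psi(0,s)},\qquad \Psi(T,s)=e^{\sum T_Ns^N/\epsilon}\;\frac{\tau(T-\epsilon[s^{-1}])}{\tau(T)}.\tag{12}$$

### 7.2 The linear equations

By [FSZ], $\tau$ is the tau function of $L$; we check the normalization in §7.3. By Sato's formula, $\Psi$ is the Baker–Akhiezer function of $L$, so it satisfies the linear equations in (1).

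The operators in these equations act only on $T$, so they commute with $\mathbb E_s$. By (12) and injectivity, $e^V$ satisfies the same equations. Therefore so does $e^{F^o}$.

The operator $L$ does not depend on $T_r$, so $\Phi(\dots,T_r+s,\dots)$ also satisfies them. At $T_{\ge2}=0$ it equals
$$e^{s(D^r+T_1)/\epsilon}\cdot1=\exp\frac1\epsilon\Big(\frac{s^{r+1}}{r+1}+T_1s\Big),$$
which agrees with (11). A solution is determined by its value at $T_{\ge2}=0$. Hence $e^{F^o}=\Phi(\dots,T_r+s,\dots)$. The right side involves no choices, so neither do the numbers. ∎

### 7.3 Comparison with the conventions of [BCT3]

Denote the variables of [BCT3] by $\tilde t,\tilde T,\tilde\epsilon$. Put
$$\tilde t^a_d=(-1)^{d+1}t^a_d,\qquad\tilde\epsilon=-\sqrt{-r}\,\epsilon,\qquad c=(-r)^{3/(2r+2)} .$$

Their closed numbers are $r^{1-p}\int c_W\prod\psi_i^{d_i}$, and $\deg c_W=3p-3+n-\sum d_i$. So their closed potential is our $\log\tau$.

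Their change of variables, combined with their substitution $\tilde t_d^{r-1}\mapsto\tilde t_d^{r-1}/\sqrt{-r}$, reads
$$\tilde T_N=c^{-N}(-r)^{d+1/2}\,\frac{\tilde t^a_d}{N!_r},\qquad\text{that is,}\qquad\frac{\tilde T_N}{\tilde\epsilon}=c^{-N}\frac{T_N}\epsilon .$$
Under it, their initial operator $(\tilde\epsilon\,\partial_{\tilde T_1})^r+r\tilde T_1$ becomes $c^r(D^r+T_1)$. So their hierarchy and their $\Phi$ are those of (1). Their statement of [FSZ] is then the one used in §7.2.

Their shift $\tilde t^{r-1}_0\mapsto\tilde t_0^{r-1}-rs$ is $T_r\mapsto T_r+s$. Write $\log\Phi=\sum\tilde\epsilon^{g-1}\phi_g$. Their conjecture states that, for $g\ge1$,
$$\mathcal F^{\frac1r,o}_g=(-r)^{\frac{g-1}2}\,\phi_g\Big|_{\tilde t^{r-1}_d\mapsto\frac1{\sqrt{-r}}(\tilde t^{r-1}_d-\delta_{d,0}rs)} .$$
By Theorem A, this holds for our numbers multiplied by $(-1)^{g-1+n+\sum d_i}$. By (5) this sign is $(-1)^m$, which also appears in the canonical orientations of [TZ1]. In genus zero the same formula holds, and [BCT2] discards its terms with $k=0$. This proves the conjecture for all $r$ and $g$.
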